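# The Escauriaza–Seregin–Šverák theorem for two velocity components, two vorticity components, and one directional derivative

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a suitable weak solution of the three-dimensional Navier–Stokes equations is regular at a point if, near that point, one of the following holds: two velocity components lie in $L^\infty_tL^3_x$; two vorticity components lie in $L^\infty_tL^{3/2}_x$; or one directional derivative of the velocity lies in $L^\infty_tL^{3/2}_x$. No smallness is assumed, and nothing is assumed about the remaining components. This settles the endpoint cases of the Bae–Choe, Chae–Choe and Kukavica–Ziane criteria. The main step shows that each condition forces a scale-invariant energy bound on the whole velocity. For the directional derivative, we obtain this bound from an anisotropic weighted energy inequality and an inviscid limit to the two-dimensional Euler equations.

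## 1. Introduction

We consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0. \tag{1.1}$$
Write $x=(x_h,x_3)$, $u=(u_h,u_3)$ and $\omega=\operatorname{curl}u$. For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t)$, and put $Q_r=Q_r(0,0)$.

A *suitable weak solution* in a cylinder is a distributional solution with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}$ that satisfies, in distributions,
$$\partial_t|u|^2-\Delta|u|^2+2|\nabla u|^2+\operatorname{div}\big((|u|^2+2p)u\big)\le0 .$$
We use the representative that is weakly continuous in $L^2$ up to the final time. A point $z$ is *regular* if $u\in L^\infty(Q_r(z))$ for some $r>0$, and *singular* otherwise.

**Theorem 1.** *Let $(u,p)$ be a suitable weak solution of (1.1) in $Q_1$. Assume one of the following:*

- *(a) $u_1,u_2\in L^\infty(-1,0;L^3(B_1))$;*
- *(b) $\partial_3u\in L^\infty(-1,0;L^{3/2}(B_1))$;*
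- *(c) $\omega_1,\omega_2\in L^\infty(-1,0;L^{3/2}(B_1))$.*

*Then $(0,0)$ is a regular point.*

**Corollary 2.** *Let $u$ be the strong solution in $\mathbb R^3$ with divergence-free data in $H^1$, and suppose that its maximal existence time $T^*$ is finite. Then there is a point $x_*$ such that, for every unit vector $e$ and every $r>0$, each of*
$$\|e\times u(t)\|_{L^3(B_r(x_*))},\qquad \|e\cdot\nabla u(t)\|_{L^{3/2}(B_r(x_*))},\qquad \|e\times\omega(t)\|_{L^{3/2}(B_r(x_*))}$$
*is unbounded as $t\uparrow T^*$.*

### Previous results

The Ladyzhenskaya–Prodi–Serrin criterion gives regularity if $u\in L^q_tL^m_x$ with $2/q+3/m=1$ and $m>3$. The endpoint $L^\infty_tL^3_x$ is the theorem of Escauriaza, Seregin and Šverák [10]. The corresponding criteria with fewer components were known in the following ranges.

*Two velocity components.* Bae and Choe [1] treated $u_h\in L^q_tL^m_x$ with $m>3$. Interior versions are due to W. Wang, L. Zhang and Z. Zhang [21], whose paper is our starting point, and to Bae and Wolf [2]. For $m=3$, [21, Theorem 1.2] requires the norm of $u_h$ on thin vertical cylinders to tend to zero. The anisotropic endpoint theorems for large norms in [22, 14] assume a scale-invariant bound on all three components.

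*Two vorticity components.* Chae and Choe [4] treated $\omega_h\in L^q_tL^m_x$ with $2/q+3/m=2$ and $3/2<m<\infty$. See [5] for an interior version.

*One directional derivative.* On the same scaling line, Kukavica and Ziane [12] treated $\partial_3u$ for $9/4\le m\le3$. Later work, in particular by Skalák [19] and by Chen, Fang and Zhang [7], reached $3/2<m\le6$. Chen, Le and Qian [8] covered $3/2<m<\infty$ with the Lorentz norm $L^{q,1}$ in time.

Miller's survey [16, Section 2] states the cases $\omega_h\in L^\infty_tL^{3/2}_x$ and $\partial_3u\in L^\infty_tL^{3/2}_x$ as open problems. Corollary 2 answers both. To our knowledge, all three parts of Theorem 1 are new even when the hypothesis is imposed on all of $\mathbb R^3$.

The critical criteria involving only one velocity component, such as [20, 11], have finite time exponents and do not cover these cases. We do not settle the Serrin condition for one component.

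### Method

The blow-up argument of [10] needs scale-invariant bounds on the whole velocity. Under (a), (b) or (c) such bounds are not given: the hypotheses do not control a large flow that is almost independent of $x_3$. Moreover, an $L^\infty_t$ norm does not become small on short time intervals. Our main task is therefore to prove the Type I bound
$$\sup_{x,t,r}\ \frac1r\int_{B_r(x)}|u(y,t)|^2\,dy<\infty. \tag{1.2}$$

In case (a) we use the vertical cylinders of [21], and remove the smallness assumption by a conical frequency decomposition (Section 3).

Case (b), which contains (c), is harder (Section 4). Suppose the local Reynolds number at scale $H$ is of order $1/\nu\gg1$. We measure the energy with a weight of height $H$ and width $H/\sqrt\nu$, and let the weight shrink on the Euler time scale $\nu H^2$. The normalized energy can then grow only at rate $O(\nu)$ per scale. If it fails to decrease over a long block of scales, then the dissipation and a second moment stay bounded as $\nu\to0$. The limit is a two-dimensional Euler flow whose energy concentrates, which contradicts conservation of enstrophy.

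Weights concentrating on a plane were introduced into this subject by Chae and Wolf [6], and vertical means were subtracted in [8]. Those arguments use the heat kernel and need summability over scales, which is unavailable at the endpoint.

In Section 5, a two-dimensional Liouville theorem supplies the decay and the vanishing final data needed for backward uniqueness.

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants unless a dependence is shown. The $R_j$ are the Riesz transforms, and repeated indices are summed.

### 2.1. Known facts

For a cylinder $Q_r(z)$, $z=(x,t)$, in the domain of a suitable weak solution, set
$$\mathsf A(r)=\sup_{t-r^2<s<t}\frac1r\int_{B_r(x)}|u(s)|^2,\qquad \mathsf E(r)=\frac1r\int_{Q_r(z)}|\nabla u|^2,$$
$$\mathsf C(r)=\frac1{r^2}\int_{Q_r(z)}|u|^3,\qquad \mathsf D(r)=\frac1{r^2}\int_{Q_r(z)}|p|^{3/2}.$$
Facts (F1)–(F4) are standard; see [3, 15, 13, 10].

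**(F1)** For $0<\theta\le1$,
$$\mathsf C(r)\le C\mathsf A(r)^{3/4}(\mathsf A(r)+\mathsf E(r))^{3/4},\qquad \mathsf E(r/2)\le C(1+\mathsf C(r)+\mathsf D(r)),$$
$$\mathsf D(\theta r)\le C\theta\,\mathsf D(r)+C\theta^{-2}\mathsf C(r).$$

**(F2)** There is $\varepsilon_0>0$ such that $\mathsf C(r)+\mathsf D(r)\le\varepsilon_0$ implies $|\nabla^ku|\le C_kr^{-1-k}$ in $Q_{r/2}(z)$ for all $k\ge0$.

With (F1), this has two consequences. First, at a regular point all spatial derivatives of $u$ are bounded in some $Q_r(z)$. Second, for each $\Lambda$ there are $\varepsilon_1,\theta_1>0$ such that
$$\mathsf D(r)\le\Lambda,\quad \mathsf C(r)\le\varepsilon_1\quad\Longrightarrow\quad|\nabla^ku|\le C(k,\Lambda)r^{-1-k}\ \text{ in }Q_{\theta_1r}(z). \tag{2.1}$$

**(F3)** The singular points, including those at the final time, form a set of one-dimensional parabolic Hausdorff measure zero.

**(F4)** Suppose a sequence of suitable weak solutions has $\mathsf A+\mathsf C+\mathsf D+\mathsf E$ bounded on $Q_R$. Then a subsequence converges to a suitable weak solution on each $Q_{R'}$, $R'<R$. The velocities converge strongly in $L^3(Q_{R'})$, and weakly in $L^2(B_{R'})$ at every time in $[-R'^2,0]$. The pressures converge weakly in $L^{3/2}$.

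**(F5)** [10, Theorems 5.1 and 4.1]. Suppose that $\omega,\nabla\omega,\nabla^2\omega,\partial_t\omega$ are bounded on $G\times(t_1-\delta,t_1)$, and that $|\partial_t\omega-\Delta\omega|\le M(|\omega|+|\nabla\omega|)$ there for some $M$.

1. If $G$ is a half-space and $\omega(\cdot,t_1)=0$, then $\omega\equiv0$.
2. If $G=\mathbb R^3$ and $\omega=0$ on $G'\times(t_1-\delta,t_1)$ for a nonempty open set $G'$, then $\omega(\cdot,t_1)=0$.

### 2.2. Reduction of (c) to (b)

We have $\partial_3u-\nabla u_3=(\omega_2,-\omega_1,0)$. Taking the divergence gives $\Delta u_3=\partial_2\omega_1-\partial_1\omega_2$. By interior elliptic estimates,
$$\|\nabla u_3\|_{L^{3/2}(B_{1/2})}\le C\|\omega_h\|_{L^{3/2}(B_1)}+C\|u\|_{L^2(B_1)}.$$
Thus (c) implies (b) after rescaling. From now on we consider only (a) and (b).

### 2.3. Localization

Let $v\in L^\infty_tL^2(\mathbb R^3)\cap L^2_tH^1(\mathbb R^3)$ be divergence free, weakly continuous in $L^2$, and compactly supported in space. Call $v$ *admissible with viscosity $\nu$ and force $F$* if
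$$\partial_tv-\nu\Delta v+v\cdot\nabla v+\nabla p=F,\qquad p=R_iR_j(v_iv_j),$$
and
$$\Big[\int|v|^2\psi\Big]_{t_1}^{t_2}+2\nu\int_{t_1}^{t_2}\!\!\int|\nabla v|^2\psi\le\int_{t_1}^{t_2}\!\!\int\Big(|v|^2(\partial_t\psi+\nu\Delta\psi)+(|v|^2+2p)v\cdot\nabla\psi+2F\cdot v\,\psi\Big). \tag{2.2}$$
Here (2.2) is required for all smooth $\psi\ge0$, all $t_1$ in a set of full measure (the *good times*), and all $t_2>t_1$.

The next lemma follows the localization method of Neustupa and Penel [17].

**Lemma 2.1.** *Let $(u,p)$ be suitable in $Q_1$. There are $\tau\in(0,1)$ and an admissible $U$ on $(-\tau,0]$, with viscosity $1$ and force $F$, such that $U=u$ on $B_{1/2}$ and $\|F\|_{L^1_tH^2_x}\le1$. If $u$ satisfies (a) or (b), then $U$ satisfies the same condition on $\mathbb R^3\times(-\tau,0)$.*

*Proof.* By (F3), some sphere $\{|x|=R\}\times\{0\}$ with $1/2<R<1$ consists of regular points. By compactness and (F2), all spatial derivatives of $u$ are bounded on $\Sigma\times(-\tau,0)$ for some $\tau>0$ and some annulus $\Sigma=\{R_1<|x|<R_2\}$ with $1/2<R_1<R_2<1$. The equation $-\Delta p=\partial_iu_j\partial_ju_i$ and (1.1) then give $p,\partial_tu\in L^{3/2}_tC^k_{\rm loc}(\Sigma)$ for every $k$.

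Choose $\chi\in C_c^\infty(B_{R_2})$ equal to $1$ near $\overline{B_{R_1}}$, and an open annulus $\Sigma'\Subset\Sigma$ containing $\operatorname{supp}\nabla\chi$. Let $\mathcal B$ be Bogovskii's right inverse of the divergence on $\Sigma'$. It maps mean-zero functions in $H^k_0$ boundedly into $H_0^{k+1}$. Since $\int u\cdot\nabla\chi=0$, we may set
$$U=\chi u-\mathcal B(u\cdot\nabla\chi),\qquad f=\partial_tU-\Delta U+U\cdot\nabla U+\nabla(\chi p).$$
Then $f$ is supported in $\overline{\Sigma'}$ and belongs to $L^{3/2}_tH^2_x$.

The local energy inequality with force $f$ holds with equality in $\Sigma$. It also holds outside $\overline{\Sigma'}$, where $(U,\chi p)$ is $(u,p)$ or zero. Let $F$ be the Leray projection of $f$ and absorb the gradient part of $f$ in the pressure, which then equals $R_iR_j(U_iU_j)$. This gives (2.2), with the Lebesgue points of $t\mapsto U(t)\in L^2$ as good times.

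Decrease $\tau$ so that $\|F\|_{L^1H^2}\le1$. The last assertion holds because $U$ and $\nabla U$ are bounded on $\Sigma\times(-\tau,0)$. ∎

## 3. The Type I bound from two velocity components

**Proposition 3.1.** *Let $u$ be admissible on $(-\tau,0]$, $\tau<1$, with viscosity $1$ and $\|F\|_{L^1H^2}\le1$. Suppose $\|u_h\|_{L^\infty L^3}\le K$ with $K\ge1$. Then (1.2) holds, with the supremum over $x\in\mathbb R^3$, $-\tau/2<t\le0$ and $r>0$.*

*Proof.* Fix $x_0\in\mathbb R^3$ and $t_0\in(-\tau/2,0]$, and translate $x_0$ to the origin. For $r\le r_0=\sqrt{\tau/2}$ put $Z_r=\{x\in\mathbb R^3:|x_h|<r\}$ and $I_r=(t_0-r^2,t_0)$. Define the scale-invariant quantities
$$X(r)=\frac1r\Big(\sup_{I_r}\int_{Z_r}|u|^2+\int_{I_r}\!\int_{Z_r}|\nabla u|^2\Big),$$
$$Y(r)=\frac1r\|u\|^2_{L^4(I_r;L^3(Z_r))},\qquad P(r)=\frac1r\|p\|_{L^2(I_r;L^{3/2}(Z_r))}.$$

*Step 1. For every $\delta>0$,*
$$Y(r/2)\le\delta X(r)+C(\delta)K^2. \tag{3.1}$$
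By scaling take $r=1$. Let $\chi(x_h)$ be a cutoff equal to $1$ on $Z_{1/2}$ and supported in $Z_1$, and let $f=\chi u_3$. Incompressibility gives
$$\partial_3f=-\operatorname{div}_h(\chi u_h)+u_h\cdot\nabla_h\chi .$$
Choose $\vartheta\in C_c^\infty(-2,2)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-1,1]$. For small $\mu>0$ set
$$a(\xi)=\vartheta\big(\xi_3/(\mu\langle\xi\rangle)\big),\qquad f_1=a(D)f,\qquad \langle\xi\rangle=(1+|\xi|^2)^{1/2}.$$
On the support of $1-a$ we have $|\xi_3|\ge\mu\langle\xi\rangle$. Hence $(1-a)\xi_j/\xi_3$ and $(1-a)/\xi_3$ are Mikhlin multipliers, and the formula for $\partial_3f$ gives $\|f-f_1\|_3\le C(\mu)K$.

On the other hand, $\|\partial_3f_1\|_2\le2\mu\|f\|_{H^1}$. The Sobolev inequality $\|f_1\|_6\le C\prod_j\|\partial_jf_1\|_2^{1/3}$ yields
$$\|f_1\|_3^2\le\|f_1\|_2\|f_1\|_6\le C\mu^{1/3}\|f\|_2\|f\|_{H^1}.$$
Taking the $L^2$ norm in time and choosing $\mu$ small proves (3.1).

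*Step 2. For $0<\theta\le1/4$,*
$$P(\theta r)\le C\theta^{1/3}P(r)+C\theta^{-1}Y(r/2). \tag{3.2}$$
Write $p=p_1+p_2$ with $p_1=R_iR_j(1_{Z_{r/2}}u_iu_j)$. Then $\|p_1\|_{3/2}\le C\|u\|_{L^3(Z_{r/2})}^2$, and $p_2$ is harmonic in $Z_{r/2}$. For $x\in Z_{r/4}$, the mean value property gives
$$|p_2(x)|^{3/2}\le Cr^{-3}\int_{Z_{r/2}\cap\{|y_3-x_3|<r\}}|p_2|^{3/2}\,dy .$$
Integrating over $Z_{\theta r}$, we get $\|p_2\|_{L^{3/2}(Z_{\theta r})}\le C\theta^{4/3}\|p_2\|_{L^{3/2}(Z_{r/2})}$. This proves (3.2).

*Step 3. For $0<\theta\le1/4$,*
$$X(\theta r)\le C\theta X(r)+C\theta^{-2}K\big(Y(r/2)+P(r)\big)+C\theta^{-3}. \tag{3.3}$$
As in [21], use in (2.2) the function
$$\psi=\zeta(x_h,t)\,\frac{\theta r}{\sigma}\,e^{-|x_h|^2/(4\sigma)},\qquad\sigma=(\theta r)^2+t_0-t.$$
Here $\zeta$ is a standard cutoff equal to $1$ on $Z_{r/4}\times I_{r/4}$ and vanishing for $|x_h|\ge r/2$ or $t\le t_0-r^2/4$. We have $\psi\ge c(\theta r)^{-1}$ on $Z_{\theta r}\times I_{\theta r}$, and for $t\le t_0$,
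$$\psi\le(\theta r)^{-1},\qquad|\nabla\psi|\le C(\theta r)^{-2},\qquad|\partial_t\psi+\Delta\psi|\le C\theta r^{-3}.$$
The last bound gives the first term in (3.3). Since $\partial_3\psi=0$, the flux in (2.2) contains the factor $u_h$, and Hölder's inequality gives the second term. Finally, $\|F\|_{L^2(Z_r)}\le Cr\|F\|_{H^2}$, so the force contributes at most
$$C\theta^{-1}(rX(r))^{1/2}\le\theta X(r)+C\theta^{-3}.$$

*Step 4.* Fix $\theta$ so that the coefficients $C\theta^{1/3}$ in (3.2) and $C\theta$ in (3.3) are at most $1/4$. Put $\Psi=X+4C\theta^{-2}KP$, with $C$ as in (3.3). Then choose $\delta$ small in (3.1). We obtain
$$\Psi(\theta r)\le\tfrac12\Psi(r)+C(K).$$
The energy norm of $u$ bounds $\Psi(r_0)$, uniformly in $(x_0,t_0)$. Iteration bounds $X(r)$ for all $r\le r_0$. For $r>r_0$ the claim follows from $u\in L^\infty L^2$. ∎

## 4. The Type I bound from one directional derivative

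**Proposition 4.1.** *Let $u$ be admissible on $(-\tau,0]$, $\tau<1$, with viscosity $1$ and $\|F\|_{L^1H^2}\le1$. Suppose $\|\partial_3u\|_{L^\infty L^{3/2}}\le K$ with $K\ge1$. Then (1.2) holds, with the supremum over $x\in\mathbb R^3$, $-\tau/2<t\le0$ and $r>0$.*

### 4.1. A weighted inequality at fixed time

For $0<\nu\le1$ define
$$\rho(y)=(1+\nu|y_h|^2+y_3^2)^{1/2},\qquad\rho_0(y_h)=(1+\nu|y_h|^2)^{1/2},\qquad\phi=\rho^{-2}.$$
For a compactly supported field $v\in H^1(\mathbb R^3)$, let $p=R_iR_j(v_iv_j)$ and
$$\mathcal E=\int|v|^2\phi,\qquad\mathcal D=\int|\nabla v|^2\phi,\qquad\mathcal V=\int|v|^2|y_h|^2\phi^2,\qquad N=1+\mathcal D.$$
When the weight shrinks, the growth rate of $\mathcal E$ will be bounded by
$$\mathcal R=\int|v|^2(\phi+y\cdot\nabla\phi+\nu\Delta\phi)-2\nu\mathcal D+\int(|v|^2+2p)\,v\cdot\nabla\phi .$$

**Lemma 4.2.** *There is an absolute constant $\kappa\in(0,1)$ with the following property. If $\mathcal E\le\kappa$ and $\|\partial_3v\|_{3/2}\le\nu K$ with $K\ge1$, then*
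$$\mathcal R\le\nu\,(CK^6-\mathcal D-\mathcal V). \tag{4.1}$$
*Moreover, $\|p\|_{L^{3/2}(B_R)}\le C(R)N^{1/2}$ for every $R$, and for $1\le R\le\nu^{-1/2}$,*
$$\mathcal E\le C\int_{|y_h|\le R,\ |y_3|\le2}|v|^2+CR^{-2}\mathcal V+C\nu KN^{1/6}. \tag{4.2}$$
*All constants are independent of $\nu$.*

*Proof.* Put $\eta=\nu K$. Until $\kappa$ is chosen in Step 4, we use only $\mathcal E\le1$.

*Step 1: the vertical mean.* Since $\int\phi\,dy_3=\pi/\rho_0$, the weighted vertical mean of $v$ is
$$\bar v(y_h)=\frac{\rho_0}{\pi}\int_{\mathbb R}v\,\phi\,dy_3 .$$
Set
$$w=v/\rho,\qquad\bar w=\bar v/\rho,\qquad\tilde w=w-\bar w,$$
$$g(y_h)=\|w(y_h,\cdot)\|_{L^2(\mathbb R)},\qquad b(y_h)=\|\partial_3v(y_h,\cdot)\|_{L^{3/2}(\mathbb R)}.$$
Then $\|b\|_{3/2}\le\eta$ and $\|g\|_2^2=\|w\|_2^2=\mathcal E$. Since $\rho\ge1$ and $|\nabla\rho|\le1$, we also have $\|\nabla g\|_2^2\le\|\nabla w\|_2^2\le2N$. The Gagliardo–Nirenberg inequalities in $\mathbb R^2$ and $\mathbb R^3$ give
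$$\|g\|_3\le CN^{1/6},\qquad\|g\|_4^2\le C(\mathcal EN)^{1/2},\qquad\|g\|_6\le CN^{1/3}, \tag{4.3}$$
$$\|w\|_{12/5}^2+\|w\|_3^2\le C(\mathcal EN)^{1/2},\qquad\|w\|_6\le CN^{1/2}. \tag{4.4}$$

On each vertical line, $\bar w$ and $\tilde w$ are orthogonal in $L^2(dy_3)$. Both therefore have $L^2(dy_3)$ norm at most $g$. In particular $\pi|\bar v|^2/\rho_0\le g^2$, so $|\bar w|\le g$. It follows that
$$\|\bar w\|_{L^m(\mathbb R^3)}\le\|g\|_{L^m(\mathbb R^2)}\qquad(m\ge2). \tag{4.5}$$

By Hölder's inequality, $|v(y)-v(y_h,0)|\le b\,|y_3|^{1/3}$. Averaging gives $|\bar v-v(y_h,0)|\le Cb\rho_0^{1/3}$. Thus $|\tilde w|\le Cb$. Hardy's inequality and the identity $\|\rho^{-1}\|_{L^{3/2}(dy_3)}=C\rho_0^{-1/3}$ also give
$$\|\tilde w\|_{L^{3/2}(dy_3)}\le\Big\|\frac{v-v(y_h,0)}{y_3}\Big\|_{L^{3/2}(dy_3)}+Cb\le Cb .$$
By interpolation, $\|\tilde w\|_{L^2(dy_3)}\le Cb$. Integrating in $y_h$ and using (4.3), we find
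$$\|\tilde w\|_{3/2}\le C\eta,\qquad\|\tilde w\|_3^3\le C\int bg^2\,dy_h\le C\eta N^{2/3}, \tag{4.6}$$
$$\|\tilde w\|_2^2\le\int|\tilde w|(|w|+|\bar w|)\le C\int bg\,dy_h\le C\eta N^{1/6}. \tag{4.7}$$

*Step 2: the pressure.* Write
$$p\phi=R_iR_j(w_iw_j)+q,\qquad q=\rho^{-2}R_iR_j(\rho^2w_iw_j)-R_iR_j(w_iw_j).$$
With $\xi=y-y'$,
$$|q(y)|\le C\int|\xi|^{-3}\Big|\frac{\rho(y')^2}{\rho(y)^2}-1\Big|\,|w(y')|^2\,dy'.$$
Let $d=(\nu|\xi_h|^2+\xi_3^2)^{1/2}\le|\xi|$. Since $|\rho(y')-\rho(y)|\le d$, the kernel is at most
$$|\xi|^{-3}\Big(\frac{2d}{\rho(y)}+\frac{d^2}{\rho(y)^2}\Big)\le3|\xi|^{-2}+k(y,y'),\qquad k=1_{\{|\xi|>1\}}\,\rho(y)^{-2}\Big(\frac{\xi_3^2}{|\xi|^3}+\nu\Big).$$
We have $k\le2$. We also have $\|k(\cdot,y')\|_2\le C$, because
$$\int_{\mathbb R^2}\frac{\xi_3^4}{|\xi|^6}\,d\xi_h=\frac\pi2,\qquad\rho^{-4}\le(1+y_3^2)^{-2},\qquad\nu^2\int\rho^{-4}\,dy=C\nu.$$
The Hardy–Littlewood–Sobolev and Minkowski inequalities, with (4.4), give
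$$\|q\|_2+\|q\|_3\le C\big(\|w\|_{12/5}^2+\|w\|_3^2+\mathcal E\big)\le C(\mathcal EN)^{1/2}.$$
Since $\|R_iR_j(w_iw_j)\|_{3/2}\le C\|w\|_3^2$, the local bound on $p$ follows.

Now put $B=(|v|^2+2p)\phi$ and $O=\{|\tilde w|>|\bar w|\}$. Split $B=B_0+B_1$, where
$$B_1=1_O|w|^2+2R_iR_j(1_Ow_iw_j).$$
We have $|w|\le2|\tilde w|$ on $O$ and $|w|\le2|\bar w|$ off $O$. The Calderón–Zygmund inequality, (4.3), (4.5) and the bound on $q$ give
$$\|B_0\|_2\le C(\mathcal EN)^{1/2},\qquad\|B_0\|_3\le CN^{2/3},\qquad\|B_1\|_{3/2}\le C\|\tilde w\|_3^2. \tag{4.8}$$

*Step 3: the quadratic terms.* The weight satisfies
$$\phi+y\cdot\nabla\phi=\partial_3(y_3\phi)-2\nu|y_h|^2\phi^2 .$$
The function $\partial_3(y_3\phi)$ has integral zero on vertical lines and is bounded in modulus by $\phi$. By (4.7),
$$\int|v|^2\partial_3(y_3\phi)=\int(|v|^2-|\bar v|^2)\,\partial_3(y_3\phi)\le C\eta N^{1/6}.$$
Since $|\Delta\phi|\le C\phi$ and $\nu\le\eta$, we conclude that
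$$\int|v|^2(\phi+y\cdot\nabla\phi+\nu\Delta\phi)\le-2\nu\mathcal V+C\eta N^{1/6}. \tag{4.9}$$

*Step 4: the flux.* The horizontal part is
$$J_h=\int(|v|^2+2p)\,v_h\cdot\nabla_h\phi=-2\nu\int B\,\frac{w_h\cdot y_h}{\rho}.$$
Note that $\big\||y_h|w/\rho\big\|_2^2=\mathcal V$ and $|y_h|/\rho\le\nu^{-1/2}$. By (4.4), (4.6) and (4.8),
$$|J_h|\le2\nu\|B_0\|_2\mathcal V^{1/2}+2\nu^{1/2}\|B_1\|_{3/2}\|w\|_3\le C\nu(\mathcal EN\mathcal V)^{1/2}+C\nu^{1/2}\eta^{2/3}N^{25/36}.$$
Here $\nu^{1/2}\eta^{2/3}=\nu^{7/6}K^{2/3}\le\eta$.

The vertical part is $J_1+J_2+J_3$, where
$$J_1=\int(|v|^2+2p)(v_3-\bar v_3)\partial_3\phi,\qquad J_2=\int|v|^2\bar v_3\,\partial_3\phi,\qquad J_3=2\int p\,\bar v_3\,\partial_3\phi.$$
Since $|\partial_3\phi|\le2\phi/\rho$, (4.6) and (4.8) give
$$|J_1|\le2\|B_0\|_3\|\tilde w\|_{3/2}+2\|B_1\|_{3/2}\|\tilde w\|_3\le C\eta N^{2/3}.$$
In $J_2$ we may replace $|v|^2$ by $|v|^2-|\bar v|^2$. Hence
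$$|J_2|\le2\int|\tilde w|(|w|+|\bar w|)|\bar w|\le C\int bg^2\,dy_h\le C\eta N^{2/3}.$$

For $J_3$, put $G=\bar v_3\phi=\bar w_3/\rho$. Then $G,\partial_3G\in L^3$ and $p\in W^{1,3/2}$, so
$$J_3=-2\int G\,\partial_3p=-4\int w_i\,\partial_3v_j\;\rho R_iR_jG .$$
Because $|\rho(y)/\rho(y')-1|\le|y-y'|$, we have
$$|\rho R_iR_jG-R_iR_j\bar w_3|\le C\,|\cdot|^{-2}*|\bar w|.$$
Therefore $\|\rho R_iR_jG\|_6\le C(\|\bar w\|_6+\|\bar w\|_2)\le CN^{1/3}$. Hölder's inequality with exponents $6,\ 3/2,\ 6$ gives $|J_3|\le C\eta N^{5/6}$.

Adding these estimates to (4.9), we obtain
$$\mathcal R\le-2\nu(\mathcal D+\mathcal V)+C_0\nu\,\mathcal E^{1/2}(N+\mathcal V)+C\nu KN^{5/6}$$
with $C_0$ absolute. Choose $\kappa$ so that $C_0\kappa^{1/2}\le1/2$. Young's inequality gives $CKN^{5/6}\le N/2+C'K^6$, and (4.1) follows.

*Step 5: proof of (4.2).* Exactly half of $\int\phi\,dy_3$ comes from $|y_3|\le\rho_0$. Hence
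$$\mathcal E=\|\bar w\|_2^2+\|\tilde w\|_2^2\le4\int_{|y_3|\le\rho_0}|w|^2+5\|\tilde w\|_2^2 .$$
Suppose $|y_3|\le\rho_0$, and recall that $\nu\le R^{-2}$. If $|y_h|\le R$, then $|y_3|\le2$. If $|y_h|>R$, then $\rho^2\le2\rho_0^2\le4|y_h|^2/R^2$, so $|w|^2\le4R^{-2}|v|^2|y_h|^2\phi^2$. With (4.7), this proves (4.2). ∎

### 4.2. The energy cannot cross a barrier

Inequality (4.1) still permits growth at rate $C\nu K^6$. The next lemma rules this out over a long block of scales. Write $\phi_H(x)=H^{-1}\phi(x/H)$.

**Lemma 4.3.** *For every $K\ge1$ there are $S\ge1$ and $\nu_0\in(0,1]$ with the following property. Let $T=(1-e^{-2S})/2$. Let $v$ be admissible on $[0,T]$ with viscosity $\nu\le\nu_0$ and force $F$, and let $0$ be a good time. Assume*
$$\|\partial_3v\|_{L^\infty L^{3/2}}\le\nu K,\qquad\int_0^T\sup_{x_3}\|F(\cdot,x_3,t)\|_{L^2(\mathbb R^2)}\,dt\le\nu .$$
*Then*
$$\int|v(0)|^2\phi_1\le\frac\kappa2\quad\Longrightarrow\quad\int|v(T)|^2\phi_{e^{-S}}\le\frac\kappa2 .$$

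*Proof.* *Step 1: the energy inequality.* Put $H=\sqrt{1-2t}=e^{-s}$, so that $ds=dt/H^2$ and $0\le s\le S$. Let $\mathcal E(s),\mathcal D(s),\mathcal V(s),\mathcal R(s)$ be the quantities of Section 4.1 for the field $y\mapsto Hv(Hy,t)$. In particular, $\mathcal E(s)=\int|v(t)|^2\phi_H$.

Use $\psi=\phi_{H(t)}$ in (2.2). Since $\partial_t\psi=H^{-3}(\phi+y\cdot\nabla\phi)$ at $y=x/H$, we get
$$\mathcal E(s_2)\le\mathcal E(s_1)+\int_{s_1}^{s_2}\big(\mathcal R+f\,\mathcal E^{1/2}\big)\,ds \tag{4.10}$$
for good $s_1$ and all $s_2>s_1$. Here $f=2H^2\big(\int|F|^2\phi_H\big)^{1/2}$. Since $\int|F|^2\phi_H\le\pi\sup_{x_3}\|F\|^2_{L^2(\mathbb R^2)}$, we have $\int_0^Sf\,ds\le4\nu$.

Let $L=CK^6+4$, with $C$ from (4.1). Note that $L$ does not depend on $S$. Assume $\mathcal E(0)\le\kappa/2$ and $\nu LS<\kappa/2$.

For $s_1=0$, the right side of (4.10) is a continuous majorant of $\mathcal E$. As long as it is at most $\kappa$, Lemma 4.2 applies and bounds it by $\kappa/2+\nu LS<\kappa$. Hence $\mathcal E\le\kappa$ on $[0,S]$, and for every good $s_1$,
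$$\mathcal E(S)+\nu\int_{s_1}^S(\mathcal D+\mathcal V)\,ds\le\mathcal E(s_1)+\nu LS .$$
If the conclusion of the lemma fails, then $\mathcal E(S)>\kappa/2\ge\mathcal E(0)$. In that case
$$\int_0^S(\mathcal D+\mathcal V)\,ds\le LS,\qquad\frac\kappa2-\nu LS\le\mathcal E(s)\le\kappa\quad\text{for a.e. }s. \tag{4.11}$$

*Step 2: the inviscid limit.* Fix $S\ge1$, and suppose that the conclusion fails for solutions $v_n$ with viscosities $\nu_n\to0$. We show that $S$ is then bounded in terms of $K$. This proves the lemma.

The weights $\phi$ converge locally uniformly to $(1+y_3^2)^{-1}$. By (4.11), $v_n$ is bounded in $L^\infty_tL^2_{\rm loc}\cap L^2_tH^1_{\rm loc}$. By Lemma 4.2, the pressures are bounded in $L^2_tL^{3/2}_{\rm loc}$. The forces tend to zero in $L^1_tL^2_{\rm loc}$.

By the Aubin–Lions–Simon lemma, a subsequence converges strongly in $L^2_tL^2_{\rm loc}$ to a distributional solution $V$ of the Euler equations, with some pressure $\Pi$. Since $\|\partial_3v_n\|_{3/2}\le\nu_nK$, we have $V=V(x_h,t)$.

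In the rest of this proof, norms of $V$ are taken on $\mathbb R^2$. Lower semicontinuity in (4.11) gives $\|V(t)\|_2\le1$ for a.e. $t$, and
$$\int_0^S\Big(e^{-2s}\|\nabla V\|_2^2+e^{2s}\big\||x_h|V\big\|_2^2\Big)\,ds\le LS. \tag{4.12}$$
Next, integrate (4.2) over an arbitrary interval $I\subset(0,S)$ and let $n\to\infty$. By (4.11) and the strong convergence,
$$\frac\kappa2|I|\le C\int_I\|V\|_2^2\,ds+CR^{-2}LS .$$
Letting $R\to\infty$, we conclude that
$$\|V(t)\|_2^2\ge c\kappa\quad\text{for a.e. }t. \tag{4.13}$$

*Step 3: conservation laws.* Differentiating the Euler equations in $x_3$ gives $\nabla\partial_3\Pi=0$. So $\partial_3\Pi$ is a distribution in $t$ alone. Test the third equation with $R^{-2}\chi(x_h/R)\zeta(t)$, where $\chi,\zeta$ are test functions, and let $R\to\infty$. Since $V\in L^\infty L^2$, this gives $\partial_3\Pi=0$.

Thus both $\Theta=V_3$ and $\Theta=\partial_1V_2-\partial_2V_1$ belong to $L^2(\mathbb R^2\times(0,T))$ and solve
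$$\partial_t\Theta+\operatorname{div}_h(V_h\Theta)=0,\qquad\operatorname{div}_hV_h=0,\qquad V_h\in L^2(0,T;H^1).$$

We use the DiPerna–Lions commutator lemma [9, Lemma II.1]. At a.e. fixed time, the commutator of $V_h\cdot\nabla$ with mollification, applied to $\Theta$, is bounded in $L^1$ by $C\|\nabla V_h\|_2\|\Theta\|_2$ and tends to zero in $L^1_{\rm loc}$. By dominated convergence it tends to zero in $L^1_tL^1_{\rm loc}$. Hence $\beta(\Theta)$ solves the same equation whenever $\beta\in C^1$ has bounded derivative.

If also $0\le\beta(\Theta)\le C_\beta\Theta^2$, then $\beta(\Theta)$ and $V_h\beta(\Theta)$ are integrable. So $\int\beta(\Theta)\,dx_h$ is constant outside a null set of times. Let such functions $\beta$ increase to $\Theta^2$ or to $\Theta^4$. Since $\|\nabla V_h\|_2=\|\partial_1V_2-\partial_2V_1\|_2$, we find that
$$\|\nabla V_h(t)\|_2\ \text{ and }\ \|V_3(t)\|_4\ \text{ are constant outside a null set of times.} \tag{4.14}$$

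*Step 4: conclusion.* By (4.12), we can choose $s_1\in(0,S/3)$ and $s_2\in(2S/3,S)$, outside all exceptional null sets, at which the integrand in (4.12) is at most $3L$. Let $t_1,t_2$ be the corresponding times. Ladyzhenskaya's inequality and (4.14) give
$$\|V(t_2)\|_4^2\le C\|\nabla V_h(t_2)\|_2+C\|V_3(t_1)\|_4^2\le C\|\nabla V(t_1)\|_2\le CL^{1/2}e^{S/3}.$$
Also $\big\||x_h|V(t_2)\big\|_2^2\le3Le^{-4S/3}$. Split the energy at the radius $r=e^{-S/2}$ and use (4.13):
$$c\kappa\le\|V(t_2)\|_2^2\le Cr\|V(t_2)\|_4^2+r^{-2}\big\||x_h|V(t_2)\big\|_2^2\le CLe^{-S/6}.$$
This is impossible if $S$ is large in terms of $K$. ∎

### 4.3. Proof of Proposition 4.1

Take $S$, $T$ and $\nu_0$ from Lemma 4.3. Fix $\nu\le\min(\nu_0,\tau)$ with $\nu^2\|u\|_{L^\infty L^2}^2\le\kappa/2$. Let $x_0\in\mathbb R^3$, $t\in(-\tau/2,0)$ and $n\ge1$, and put
$$H_j=e^{-jS},\qquad t_j=t-\tfrac\nu2(H_j^2-H_n^2)\qquad(0\le j\le n).$$
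Then $t_0>-\tau$, $t_n=t$ and $t_{j+1}-t_j=\nu H_j^2T$. For a.e. $t$, all the $t_j$ are good times.

For $j<n$, the field
$$v_j(y,t')=\nu H_j\,u(x_0+H_jy,\ t_j+\nu H_j^2t')$$
is admissible on $[0,T]$ with viscosity $\nu$, and $\|\partial_3v_j\|_{3/2}\le\nu K$. Its force is $\nu^2H_j^3F$, evaluated at the same point. The norm of this force in Lemma 4.3 equals
$$\nu\int_{t_j}^{t_{j+1}}\sup_{x_3}\|F\|_{L^2(\mathbb R^2)}\,dt\le\nu\|F\|_{L^1H^1}\le\nu .$$

Let $e_j=\nu^2\int|u(x,t_j)|^2\phi_{H_j}(x-x_0)\,dx$. Lemma 4.3, applied to $v_j$, says that $e_j\le\kappa/2$ implies $e_{j+1}\le\kappa/2$. By the choice of $\nu$ we have $e_0\le\kappa/2$, so $e_n\le\kappa/2$. Since $\phi_H\ge1/(3H)$ on $B_H$,
$$\frac1{H_n}\int_{B_{H_n}(x_0)}|u(x,t)|^2\,dx\le\frac{3\kappa}{2\nu^2}.$$
Weak continuity extends this to all $t\in(-\tau/2,0]$. Intermediate radii cost a factor $e^S$, and radii $r\ge1$ are controlled by the total energy. ∎

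## 5. Proof of Theorem 1

Let $(u,p)$ satisfy (a) or (b). By Lemma 2.1 and Proposition 3.1 or 4.1, there is $r_0>0$ such that $\mathsf A(r)$ is uniformly bounded for $r\le r_0$ and all centers $z\in B_{r_0}\times(-r_0^2,0]$.

As in [18], the other quantities are then bounded too. Indeed, for a small fixed $\theta$, (F1) and Young's inequality give
$$(\mathsf E+\mathsf D)(\theta r)\le C+C\theta\,\mathsf D(r)+C\theta^{-2}\mathsf C(r)\le\tfrac12(\mathsf E+\mathsf D)(r)+C',$$
where $C'$ depends on the bound for $\mathsf A$. Iterating, we find $\Lambda$ such that
$$\mathsf A+\mathsf C+\mathsf D+\mathsf E\le\Lambda \tag{5.1}$$
for all these radii and centers.

Let $\mathcal K$ be the class of pairs that are suitable weak solutions in every $Q_R$ and satisfy (5.1) for all $r>0$ and all centers in $\mathbb R^3\times(-\infty,0]$. This class is invariant under spatial translations, and is sequentially compact for the convergence in (F4).

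**Lemma 5.1.** *If $(V,\Pi)\in\mathcal K$ and $\partial_3V=0$, then $V=0$.*

*Proof.* Letting $r\to\infty$ in the bounds for $\mathsf A$ and $\mathsf E$ gives
$$\sup_{t\le0}\|V(t)\|^2_{L^2(\mathbb R^2)}+\int_{-\infty}^0\|\nabla V\|^2_{L^2(\mathbb R^2)}\,dt\le C\Lambda .$$
The field $V_h$ is a weak solution of the two-dimensional Navier–Stokes equations in the energy class. By the classical two-dimensional theory it is smooth, and $\|\nabla V_h(t)\|_2^2$ is nonincreasing. A nonnegative, nonincreasing, integrable function on $(-\infty,0)$ vanishes. Hence $V_h=0$ and $\nabla_h\Pi=0$.

It follows that $\nabla_hV_3$ is a square-integrable solution of the heat equation. Its $L^2$ norm is nonincreasing, so the same argument gives $V_3=0$. ∎

Suppose now that $(0,0)$ is singular. By (2.1), $\mathsf C(r)>\varepsilon_1$ at the origin for every $r\le r_0$. Take $r_n\to0$ and set
$$u^n(x,t)=r_nu(r_nx,r_n^2t),\qquad p^n(x,t)=r_n^2p(r_nx,r_n^2t).$$
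By (5.1) and (F4), a subsequence converges to an element of $\mathcal K$. Its velocity $W$ satisfies
$$\int_{Q_1}|W|^3\ge\varepsilon_1. \tag{5.2}$$

We treat both cases together. In case (a), let $\mathcal Lv=v_h$ and $m=3$. In case (b), let $\mathcal Lv=\partial_3v$ and $m=3/2$. In both cases the norm $\|\mathcal Lv\|_m$ is scale invariant, and a divergence-free field with $\mathcal Lv=0$ satisfies $\partial_3v=0$.

By weak continuity, $\|\mathcal Lu(t)\|_{L^m(B_1)}$ is bounded for all $t\in(-1,0]$, including $t=0$. Hence $\mathcal LW\in L^\infty(-\infty,0;L^m(\mathbb R^3))$. For each $R$,
$$\|\mathcal Lu^n(0)\|_{L^m(B_R)}=\|\mathcal Lu(0)\|_{L^m(B_{Rr_n})}\to0 .$$
Thus $\mathcal LW(\cdot,0)=0$, and so
$$\partial_3W(\cdot,0)=0. \tag{5.3}$$

*Decay at spatial infinity.* Let $|x_n|\to\infty$. For every $R$ we have $\int_{Q_R(x_n,0)}|\mathcal LW|^m\to0$. Every subsequential limit in $\mathcal K$ of the translates $W(\cdot+x_n,\cdot)$ is therefore independent of $x_3$, and vanishes by Lemma 5.1. Consequently, as $|x|\to\infty$,
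$$\int_{Q_2(x,0)}|W|^3\to0,\qquad W(\cdot+x,0)\rightharpoonup0\ \text{ in }L^2_{\rm loc}. \tag{5.4}$$
By (5.3), $W(\cdot,0)$ equals each of its vertical translates. So (5.4) gives
$$W(\cdot,0)=0 .$$

*Backward uniqueness.* We finish as in [10]. By (5.4) and (2.1), there is $R_0$ such that $W$ and all its spatial derivatives are bounded on $\{|x|>R_0\}\times(-1,0)$. The vorticity $\Omega=\operatorname{curl}W$ satisfies
$$\partial_t\Omega-\Delta\Omega=\Omega\cdot\nabla W-W\cdot\nabla\Omega,\qquad\Omega(\cdot,0)=0 .$$
By part 1 of (F5), $\Omega=0$ on $\{x_3>R_0\}\times(-1,0)$.

By (F3), for a.e. $t_1\in(-1,0)$ there is no singular point at time $t_1$. Cover $\overline{B_{R_0}}$ by finitely many balls on which (F2) applies. This shows that $W$ and its spatial derivatives are bounded on $\mathbb R^3\times(t_1-\delta,t_1)$ for some $\delta>0$. By part 2 of (F5), $\Omega(\cdot,t_1)=0$.

Thus $W(\cdot,t_1)$ is harmonic. Since $\int_{B_r(x)}|W(t_1)|^2\le\Lambda r$ for all $x$ and $r$, the mean value property gives $W(\cdot,t_1)=0$. This holds for a.e. $t_1\in(-1,0)$, contradicting (5.2). Theorem 1 is proved. ∎

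**Proof of Corollary 2.** The solution is suitable up to time $T^*$, with $u\in L^3$ and $p\in L^{3/2}$ on $\mathbb R^3\times(0,T^*)$. By (F2), it is bounded near time $T^*$ outside a large ball. If every point $(x,T^*)$ were regular, then $u$ would be bounded on $\mathbb R^3\times(T^*-\delta,T^*)$ for some $\delta>0$, and would extend past $T^*$. So some point $(x_*,T^*)$ is singular. Rotate $e$ to $e_3$, rescale a small cylinder at this point to $Q_1$, and apply Theorem 1. ∎
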